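\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\vep{\varepsilon}
\def\He{\mathrm{He}}
\title{Well-posedness and classification of singularities for the two-phase supercooled Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove global existence and uniqueness of physical solutions to the one-dimensional two-phase supercooled Stefan problem, under a condition on the temperature at the initial interface only. This answers a question of Baker and Shkolnikov. The proof rests on a complete classification of the singularities at positive times, valid for arbitrary integrable data, with one phase or two. After any positive time there are finitely many singular times. At each of them, the front arrives either at the universal rate $\sqrt{2(t_0-t)\log|\log(t_0-t)|}$, and then jumps, or at a rate $(t_0-t)^{1/k}$ with $k\geq3$ an integer, and then jumps if and only if $k$ is even. The regimes found by Herrero and Vel\'azquez are therefore the only ones. For the one-phase problem, and for a superheated solid, we also show that only the first regime occurs outside of a countable set of values of the feedback parameter.
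\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the two-phase supercooled Stefan problem
\begin{equation}\label{eq:stefan}
\begin{cases}
u_t=\frac12u_{xx} & t>0,\; x>\Lambda_t,\\
u_t=\frac\kappa2u_{xx} & t>0,\; x<\Lambda_t,\\
u(\Lambda_t,t)=0,\quad \dot\Lambda_t=\frac12u_x(\Lambda_t+,t)-\frac{\gamma\kappa}{2}u_x(\Lambda_t-,t) & t>0,\\
u(\cdot,0-)=u_0,\quad \Lambda_{0-}=0,
\end{cases}
\end{equation}
where $\kappa>0$, $\gamma\in\{1,-1\}$, and $0\leq u_0\in L^1(\R)$. These assumptions are in force throughout.

A supercooled liquid lies to the right of the front $\Lambda$, and its solid lies to the left. The function $u\geq0$ measures the distance of the temperature from the melting point, in units of the latent heat. The solid is below the melting point if $\gamma=1$, and then $\Lambda$ is nondecreasing. It is superheated if $\gamma=-1$, and then $\Lambda$ can move in both directions. When $u_0=0$ on $(-\infty,0)$ the value of $\gamma$ is irrelevant, and we recover the one-phase problem of \cite{DNS,Munoz}, with feedback parameter $\alpha=\int u_0$ and initial density $u_0/\alpha$.

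Classical solutions can break down in finite time \cite{Sherman}, so we use the probabilistic formulation of \cite{BS,DNS}. Particles are distributed according to $u_0$, perform Brownian motions, and are absorbed when they meet the front. Let $B$ be a standard Brownian motion started at $0$. By a \emph{curve} we mean a right-continuous function $\Lambda$ with left limits, with the convention $\Lambda_{0-}=0$. Given a curve, set
\begin{equation}\label{eq:ML}
M^+_t=\sup_{0\leq r\leq t}(\Lambda_r-B_r)_+,\qquad M^-_t=\sup_{0\leq r\leq t}(\sqrt\kappa B_r-\Lambda_r)_+,\qquad L^\pm_t=\E\int_0^{M^\pm_t}u_0(\pm x)\,dx.
\end{equation}
A particle started at $\pm x$, $x>0$, has been absorbed by time $t$ when $x\leq M_t^\pm$. Thus $L^\pm_t$ are the masses absorbed from the two sides. The surviving particles have density $u=u^++u^-$, where
\begin{equation}\label{eq:u}
\begin{aligned}
u^+(x,t)&=\E\big[u_0(x-B_t);\,x-B_t>M^+_t\big],\\
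u^-(x,t)&=\E\big[u_0(x-\sqrt\kappa B_t);\,x-\sqrt\kappa B_t<-M^-_t\big].
\end{aligned}
\end{equation}
For $t>0$, we define $u(\cdot,t-)$ by the same formulas with $M^\pm_{t-}$ in place of $M^\pm_t$. Finally, let
\begin{equation}\label{eq:Q}
Q(x,t)=\int_{\Lambda_{t-}}^x\big(1-u(y,t-)\big)\,dy.
\end{equation}

\begin{defn}\label{def:physical}
A curve $\Lambda$ is a solution to \eqref{eq:stefan} if $\Lambda=\Gamma[\Lambda]:=L^++\gamma L^-$. It is a physical solution if, in addition, for every $t\geq0$,
\begin{equation}\label{eq:physical}
(\Lambda_t-\Lambda_{t-})\,Q(x,t)\leq0\quad\text{for all $x$ between $\Lambda_{t-}$ and $\Lambda_t$.}
\end{equation}
\end{defn}

Condition \eqref{eq:physical} says that a jump stops, at the latest, when the mass it has swept no longer pays for its length. It is implied by the physical jump conditions of \cite{BS,DNS,Munoz}, so our results apply to the solutions considered there.

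In the one-phase case, F. Delarue, S. Nadtochiy, and M. Shkolnikov \cite{DNS} proved uniqueness for bounded data with locally finitely many changes of monotonicity. For arbitrary integrable data, S. Munoz \cite{Munoz} showed that singular times are locally finite in $(0,\infty)$, that the inverse of $\Lambda$ is $C^1$, and that short-time uniqueness implies global uniqueness. These works rely on a comparison principle and on an obstacle problem which are specific to one phase. For two phases, existence results are due to I. G\"otz and B. Zaltzman \cite{GZ} when $\gamma=1$, and to G. Baker and M. Shkolnikov \cite{BS} when $\gamma=-1$. The latter authors left open the problem of finding conditions on $u_0$ under which the physical solution is unique. Uniqueness for a different two-phase model, the radial problem with surface tension, was obtained in \cite{GNS}.

Our first result settles the question of \cite{BS}, for both signs of $\gamma$.

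\begin{thm}\label{thm:wp}
\begin{enumerate}
\item[(a)] For every $t_0>0$, a physical solution to \eqref{eq:stefan} on $[0,t_0)$ has exactly one extension to a physical solution on $[0,\infty)$.
\item[(b)] Assume that
\begin{equation}\label{eq:H}
\operatorname*{ess\,lim\,sup}_{x\downarrow0}u_0(x)+\operatorname*{ess\,lim\,sup}_{x\uparrow0}u_0(x)<1.
\end{equation}
Then \eqref{eq:stefan} has exactly one physical solution on $[0,\infty)$. It is smooth, and satisfies \eqref{eq:stefan} classically, outside of a finite set of times.
\end{enumerate}
\end{thm}

Assumption \eqref{eq:H} holds, in particular, under the natural compatibility condition $u_0(0\pm)=0$. No smallness, regularity, or monotonicity is required away from the origin. It was observed in \cite{BS} that the direction of a jump is ambiguous if both phases are supercritical at the front. By part (a), this can only be an issue at $t=0$. Some condition at the initial interface is needed even when there are no jumps at all.

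\begin{prop}\label{prop:nonunique}
Let $\gamma=-1$, $\kappa=1$, and $u_0=\beta\chi_{(-1,1)}$ with $\pi/4<\beta<1$. Then \eqref{eq:stefan} has at least three physical solutions that are continuous on $[0,\infty)$ and smooth on $(0,\infty)$.
\end{prop}

We obtain Theorem \ref{thm:wp} from a description of all possible singularities.

\begin{defn}\label{def:singular}
A time $t_0>0$ is regular if $\Lambda$ is $C^\infty$ near $t_0$, and singular otherwise. We call $t_0$ a freezing singular time, respectively a melting singular time, if
\begin{equation}\label{eq:fast}
\lim_{t\uparrow t_0}\frac{\Lambda_{t_0-}-\Lambda_t}{\sqrt{t_0-t}}=+\infty,\quad\text{respectively}\quad-\infty.
\end{equation}
\end{defn}

Melting singular times require $\gamma=-1$. In that case, the change of variables $(x,t)\mapsto(-x,\kappa t)$ exchanges the two phases and the two types of singular time, and replaces $\kappa$ by $1/\kappa$. It is therefore enough to describe the freezing ones. We write $f\sim g$ when $f/g\to1$.

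\begin{thm}\label{thm:class}
Let $\Lambda$ be a physical solution to \eqref{eq:stefan}. For every $\delta>0$ there are finitely many singular times in $[\delta,\infty)$, and each of them is either freezing or melting. Let $t_0$ be a freezing singular time and $x_0=\Lambda_{t_0-}$. Then there is an integer $k=k(t_0)\geq2$, the order of $t_0$, such that the following holds as $t\uparrow t_0$ and $x\downarrow0$.
\begin{enumerate}
\item[(i)] If $k=2$, then
\[
x_0-\Lambda_t\sim\sqrt{2(t_0-t)\log\log\frac1{t_0-t}},\qquad u(x_0+x,t_0-)-1\sim\frac1{2\log\log(1/x)}.
\]
\item[(ii)] If $k\geq3$, then, for some $a>0$,
\[
x_0-\Lambda_t\sim\Big(\frac{t_0-t}{a}\Big)^{1/k},\qquad u(x_0+x,t_0-)-1\sim\binom k2a\,(-x)^{k-2}.
\]
\end{enumerate}
We have $\Lambda_{t_0}=\inf\{x>x_0:Q(x,t_0)>0\}$, and $\Lambda$ jumps at $t_0$ if and only if $k$ is even. Moreover, there are an integer $j\geq2$ and a constant $a'>0$ such that
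\begin{equation}\label{eq:exit}
\Lambda_t-\Lambda_{t_0}\sim\Big(\frac{t-t_0}{a'}\Big)^{1/j}\quad\text{as }t\downarrow t_0.
\end{equation}
If $k$ is odd, then $(j,a')=(k,a)$. If $k$ is even, then $j$ is even, and $j-1$ is the order of vanishing of $Q(\cdot,t_0)$ at $\Lambda_{t_0}$.
\end{thm}

The behaviors (i) and (ii) were found, for classical one-phase solutions, by M. Herrero and J. Vel\'azquez \cite{HV}. Theorem \ref{thm:class} shows that no others exist. In particular, a singularity of infinite order is impossible. It also shows that the lower bound $x_0-\Lambda_t\geq c\sqrt{t_0-t}$ before a jump, whose sharpness was left open in \cite[Rem.~5.5]{Munoz}, is never sharp, and that the estimate $\dot\Lambda_t=O(|t-t_0|^{-1/2})$ conjectured in \cite[Sec.~1]{HLS} fails before every jump.

Two recent works are related. M. Engelstein, I. Kim, and S. Munoz \cite{EKM} study the one-phase problem in all dimensions, in the regime where it reduces to an obstacle problem with constant source. They sort the points of the top singular stratum by a frequency in $\{2,3,\dots,\infty\}$, and obtain Taylor expansions when the frequency is at least $3$. That regime does not include the jumps above, across which $u(\cdot,t_0-)\not\equiv1$. D. Kriventsov and G. Weiss \cite{KW} classify the singularities of radial solutions of the classical Stefan problem.

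The next result bounds the number and the orders of the singular times together. Let $Z(t)$ be the number of sign changes of $u(\cdot,t)-1$ on $\R$.

\begin{thm}\label{thm:count}
Let $\Lambda$ be a physical solution to \eqref{eq:stefan}, and let $t_1>0$ be a regular time. Then $Z(t_1)<\infty$, and
\begin{equation}\label{eq:count}
\sum_{t>t_1\ \mathrm{singular}}\big\lfloor k(t)/2\big\rfloor\leq\tfrac12Z(t_1).
\end{equation}
If $u_0$ is continuous and compactly supported, and $u_0(0)=0$, then \eqref{eq:count} also holds for $t_1=0$.
\end{thm}

It was conjectured in \cite{HV} that the regime of lowest order occurs for an open set of initial data (see \cite[Sec.~1.1]{EKM}). In our setting, this follows at once.

\begin{cor}\label{cor:open}
Assume that $u_0$ is continuous and compactly supported in $[0,\infty)$, with $u_0(0)=0$. If $u_0-1$ changes sign exactly twice and $2\int xu_0<(\int u_0)^2$, then the physical solution has exactly one singular time, and its order is $2$.
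\end{cor}

Indeed, the moment condition forces a jump by \cite[Thm.~1.1]{HLS}. Its order is even, and \eqref{eq:count} applies with $Z(0)=2$. If $u_0$ takes the value $1$ only twice, and transversally, then these hypotheses persist under small $C^1$ perturbations among nonnegative data supported in a fixed interval $[0,R]$.

Our last result says that all other regimes are exceptional. Since $\gamma$ is irrelevant for one phase, it includes the one-phase problem.

\begin{thm}\label{thm:generic}
Let $\gamma=-1$. Assume that $u_0(x)\to0$ as $x\to0$ and that $\int_0^\infty u_0>0$. For $\alpha>0$, let $\Lambda^\alpha$ be the physical solution with initial datum $\alpha u_0\chi_{x>0}+u_0\chi_{x<0}$. Then, for all but countably many $\alpha$, every singular time of $\Lambda^\alpha$ has $k=j=2$.
\end{thm}

A generic front is thus smooth except for finitely many jumps. It enters each jump with the law of the iterated logarithm, and leaves it like a square root. We do not prove genericity for two phases with $\gamma=1$, nor do we construct solutions of each prescribed order.

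The proofs are organized as follows. Section \ref{sec:basic} contains the short-time theory. It uses the running maximum in \eqref{eq:ML} in the manner of S. Ledger and A. S\o jmark \cite{LS}. When $u^+$ is near the critical value $1$, the contraction is so weak that a second phase could destroy it. It survives if $1-u^+$ vanishes to finite order at the front while $u^-$ vanishes to infinite order. Our task is to show that this is the situation after every singular time.

In Section \ref{sec:regular}, we show that every singular time satisfies \eqref{eq:fast}, and deduce that the phase left behind by the front vanishes to infinite order.

Section \ref{sec:rates} is the core of the paper. We write Duhamel's formula for $u^+$ at the singular time, and evaluate it behind the front, where $u^+=0$. This gives a scalar integral equation for the inverse of the absorbed mass. A positivity property of its kernel leads to a differential inequality, which separates (i) from (ii). The twice integrated temperature used there is classical \cite{FPHO,HV}, and the reduction of a potential identity to an ordinary differential equation is close in spirit to \cite{KW}. Infinite order is excluded by a quasi-analyticity argument in a complex sector.

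In Section \ref{sec:continuation} we continue the solution past a singular time, and show that each such time uses up sign changes of $u-1$. The idea of paying for singularities with earlier oscillations comes from \cite{Munoz}, where it is applied to $u_x$. Finally, Section \ref{sec:generic} proves Theorem \ref{thm:generic} by assigning a different rational point to each exceptional value of $\alpha$.

\section{Analysis of solutions and the short-time theory}\label{sec:basic}
We write $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$, $\varphi=p_1$, and $\Phi(x)=\int_{-\infty}^x\varphi$. We set $B^*_t=\max_{[0,t]}|B|$ and $\|\Lambda\|_t=\sup_{[0,t]}|\Lambda|$. The notation $O(r^\infty)$ means $O(r^N)$ for every $N$. The heat polynomial $H_i$ is the polynomial solution of $\partial_tH=\frac12\partial_{xx}H$ with $H_i(x,0)=x^i$. We have $H_i(\xi\sqrt\sigma,-\sigma)=\sigma^{i/2}\He_i(\xi)$, where the Hermite polynomial $\He_i$ is monic and has $i$ simple real zeros.

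\subsection{Representation formulas for $u$}
We first collect some standard properties of absorbed Brownian motion (cf.\ \cite{DNS} and \cite[Sec.~2.1]{Munoz}). Analogous statements hold for $u^-$.

\begin{lem}\label{lem:basic}
Let $\Lambda$ be a curve, and let $0\leq s<t$.
\begin{enumerate}
\item[(a)] The function $u^+(\cdot,t-)$ vanishes for $x\leq\Lambda_{t-}$ and is bounded by $p_t*(u_0\chi_{x>0})$. Moreover, $u^+(\cdot,t)=u^+(\cdot,t-)\chi_{x>\Lambda_t}$ and $L^+_t+\int u^+(\cdot,t)=\int_0^\infty u_0$.
\item[(b)] The curve $\Lambda_{s+\cdot}-\Lambda_s$, with initial datum $u(\Lambda_s+\cdot,s)$, has absorbed masses $L^\pm_{s+\cdot}-L^\pm_s$ and density $u(\Lambda_s+\cdot,s+\cdot)$.
\item[(c)] For every $x$,
\begin{equation}\label{eq:FK}
u^+(x,t-)=\E\Big[u^+(x+B_{t-s},s);\ \inf_{0<r\leq t-s}(x+B_r-\Lambda_{t-r})>0\Big].
\end{equation}
\item[(d)] The function $u^+$ is caloric in the open set $\{x>\max(\Lambda_{t-},\Lambda_t),\,t>0\}$. As $t'\uparrow t$, $u^+(\cdot,t')$ converges locally smoothly on $(\Lambda_{t-},\infty)$ to $u^+(\cdot,t-)$, which is real analytic there.
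\item[(e)] If $\Lambda$ is continuous on $[s,t)$, then, for $x\neq\Lambda_{t-}$,
\begin{equation}\label{eq:duhamel}
u^+(x,t-)=\big(p_{t-s}*u^+(\cdot,s)\big)(x)-\int_{(s,t)}p_{t-r}(x-\Lambda_r)\,dL^+_r.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from \eqref{eq:u}, Fubini's theorem, and the relations $M^+_{t-}\geq\Lambda_{t-}-B_t$ and $M_t^+=\max(M^+_{t-},\Lambda_t-B_t)$. Part (b) is the Markov property at time $s$. For (c), we write \eqref{eq:u} in terms of the Brownian motion $r\mapsto B_{t-r}-B_t$, and apply its Markov property at time $t-s$. By the strong Markov property, in any rectangle to the right of the front, $u^+(x,t-)$ is then the caloric extension of its bounded values on the parabolic boundary. This gives (d). Finally, $p_{t-s}*u^+(\cdot,s)-u^+(\cdot,t-)$ is the density that the particles absorbed during $(s,t)$ would have at time $t$, had they kept moving. A particle absorbed at time $r$ is located at $\Lambda_r$, so \eqref{eq:duhamel} holds for a.e.\ $x$. Both sides are continuous for $x\neq\Lambda_{t-}$.
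\end{proof}

In particular, $u$ is bounded for $t\geq\delta>0$, and tends to $0$ as $|x|\to\infty$, locally uniformly in $t>0$. Solutions have bounded variation, and by (b) they can be restarted and concatenated. By (a), every solution satisfies
\begin{equation}\label{eq:balance}
Q(\Lambda_t,t)=0.
\end{equation}
Conversely, if $\Lambda$ is a solution on $[0,t)$, then any value $\Lambda_t\geq\Lambda_{t-}$ satisfying \eqref{eq:balance} extends it to a solution on $[0,t]$.

We will also use the classical similarity solutions. For $\Lambda_t=c\sqrt t$, the surviving density that corresponds to the datum $\chi_{x>0}$ is $1-\Phi(-x/\sqrt t)/\Phi(-c)$. Integrating its flux at the front, we find
\begin{equation}\label{eq:similarity}
\E M_t^+=\frac{\varphi(c)}{\Phi(-c)}\sqrt t\qquad\text{when }\Lambda_t=c\sqrt t,\ c\in\R.
\end{equation}

\subsection{Short-time existence and uniqueness}
The two lemmas below adapt the argument of \cite{LS} to two phases. We start with subcritical data.

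\begin{lem}\label{lem:sub}
Assume that $u_0(\pm x)\leq\beta_\pm$ for a.e.\ $x\in(0,\rho)$, where $\beta_++\beta_-<1$. There exist $T>0$ and $\theta<1$, depending only on $\beta_\pm$, $\rho$, $\kappa$, and an upper bound for $\int u_0$, such that
\begin{equation}\label{eq:contraction}
\|\Gamma[\Lambda^1]-\Gamma[\Lambda^2]\|_t\leq\theta\|\Lambda^1-\Lambda^2\|_t\quad\text{whenever }t\leq T\text{ and }\|\Lambda^1\|_t,\|\Lambda^2\|_t\leq\rho/8.
\end{equation}
For a short time, there is a continuous solution with $\Lambda_0=0$, and every physical solution agrees with it near $t=0$.
\end{lem}
\begin{proof}
Let $D=\|\Lambda^1-\Lambda^2\|_t\leq\rho/4$. The two running maxima differ by at most $D$, so
\[
|L^{+,1}_t-L^{+,2}_t|\leq\beta_+D+\int_\rho^\infty u_0(x)\,\P(x-D\leq M_t^{+,1}<x+D)\,dx.
\]
A particle started at $x\geq3\rho/4$ must reach the level $\rho/2$ before it is absorbed. Hence $\P(M^{+,1}_t\geq x)=\int_0^tq_{x-\rho/2}(r)\psi(r)\,dr$, where $q_y(r)=yp_r(y)/r$ is the first passage density and $\psi\in[0,1]$ does not depend on $x$. Since $\sup_{y\geq\rho/4}\int_0^T|\partial_yq_y|\,dr\to0$ as $T\to0$, the integral above is at most $o(1)D\int u_0$. The same estimate holds for $L^-$, which proves \eqref{eq:contraction}.

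As $\|\Gamma[0]\|_t\to0$ when $t\to0$, Banach's theorem gives a fixed point among the continuous curves with $\Lambda_0=0$ and $\|\Lambda\|_t\leq\rho/8$. Any physical solution has $\Lambda_0=0$, because $xQ(x,0)>0$ for small $x\neq0$. By right-continuity, \eqref{eq:contraction} applies to it for a short time.
\end{proof}

Next, we allow one phase to be critical, provided that the other vanishes to infinite order.

\begin{lem}\label{lem:crit}
Assume that $u_0$ is bounded and that $u_0(-x)=O(x^\infty)$ as $x\downarrow0$. Let $c,\rho>0$ and $d\geq1$.
\begin{enumerate}
\item[(a)] If $u_0(x)\leq1-cx^d$ on $(0,\rho)$, then for a short time there is a continuous solution with $\Lambda_0=0$. It satisfies $L^-_t=O(t^\infty)$, and every solution with $\Lambda_0=0$ agrees with it near $t=0$.
\item[(b)] If $u_0(x)\geq1+cx^d$ on $(0,\rho)$, then no solution has $\Lambda_0=0$.
\end{enumerate}
\end{lem}
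\begin{proof}
Let $\Lambda$ be a solution with $\Lambda_0=0$. Since $\Lambda\geq-L^-$, we have $M^-_t\leq L^-_t+\sqrt\kappa B^*_t$, and so $L^-_t\leq C_N(L^-_t+\sqrt t)^N$ for every $N$. As $L_t^-\to0$, this gives $L^-_t=O(t^\infty)$. For small $T$, the solution therefore belongs to the class $\mathcal K$ of curves with $-t\leq\Lambda_t\leq\rho/8$ on $[0,T]$. Every curve in $\mathcal K$ satisfies
\begin{equation}\label{eq:Mbounds}
M^-_t\leq t+\sqrt\kappa B^*_t,\qquad(-B_t-t)_+\leq M^+_t\leq\rho/8+B^*_t.
\end{equation}

In case (b), \eqref{eq:Mbounds} and the inequality $\E M^+_t\geq\E(\Lambda_t-B_t)=\Lambda_t$ give
\[
L^+_t\geq\E\Big[M^+_t-(M^+_t-\rho)_++\frac{c}{d+1}(M_t^+\wedge\rho)^{d+1}\Big]\geq\Lambda_t+c't^{(d+1)/2}
\]
for small $t$. This contradicts $L^+_t=\Lambda_t+O(t^\infty)$.

In case (a), let $\Lambda^1,\Lambda^2\in\mathcal K$ and $D=\|\Lambda^1-\Lambda^2\|_T\leq\rho/4$. By \eqref{eq:Mbounds}, $|L^{-,1}_t-L^{-,2}_t|\leq C_Nt^ND$. Writing $M=M_t^{+,2}$, we also have
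\[
L^{+,1}_t-L^{+,2}_t\leq\E\int_M^{M+D}u_0\leq D\,\E\big[1-cM^d;\,B^*_t\leq\rho/2\big]+CD\,\P(B^*_t>\rho/2).
\]
Using the lower bound in \eqref{eq:Mbounds} and exchanging the two curves, we obtain, for small $T$,
\begin{equation}\label{eq:weakcontraction}
|\Gamma[\Lambda^1]_t-\Gamma[\Lambda^2]_t|\leq(1-c't^{d/2})D,\qquad0\leq t\leq T.
\end{equation}
Suppose that both curves are solutions vanishing at $0$, and that $D>0$. Choosing $\delta>0$ with $\|\Lambda^1-\Lambda^2\|_\delta\leq D/2$, we get $D\leq\max(1/2,1-c'\delta^{d/2})D$, which is absurd.

For existence, let $\omega(t)=t^{1/(2d+3)}$, and let $\mathcal K'\subset\mathcal K$ consist of the continuous curves with $-t\leq\Lambda_t\leq\omega(t)$. On $\mathcal K'$ we have $L^-_t=O(t^\infty)$ and $L^+_t\leq\omega(t)-c\,\omega(t)^{d+1}/(d+1)+C\sqrt t$. Thus $\Gamma$ maps $\mathcal K'$ into itself if $T$ is small. By \eqref{eq:weakcontraction}, the diameters $D_n$ of the nested sets $\Gamma^n(\mathcal K')$ satisfy $D_{n+1}\leq\max\{2\omega(\delta),(1-c'\delta^{d/2})D_n\}$ for every $\delta\in(0,T]$. Hence $D_n\to0$, and the closures of these sets shrink to a fixed point.
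\end{proof}

\section{Regular times and the decoupling of the phases}\label{sec:regular}
We now show that a singularity can only form if the front moves faster than the parabolic scale, in a definite direction.

\begin{prop}[Regularity criterion]\label{prop:regular}
Let $\Lambda$ be a physical solution on $[0,t_0)$, let $x_0=\Lambda_{t_0-}$, and assume that neither limit in \eqref{eq:fast} holds. Then $u(x,t-)\to0$ as $(x,t)\to(x_0,t_0)$ with $t\leq t_0$. If $\Lambda$ is a physical solution beyond $t_0$, then $t_0$ is regular, and \eqref{eq:stefan} holds classically near $t_0$.
\end{prop}
\begin{proof}
\emph{Step 1: $u$ tends to zero.} There exist $R>0$ and $\sigma_i\downarrow0$, with $\sigma_1<t_0/2$, such that $\Lambda_{t_0-\sigma_i}\geq x_0-R\sqrt{\sigma_i}$. We use \eqref{eq:FK} with $s=t_0/2$, keeping only the constraints at the times $t_0-\sigma_1,\dots,t_0-\sigma_n$. This gives
\[
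\limsup_{(x,t)\to(x_0,t_0),\ t\leq t_0}u^+(x,t-)\leq C\,\P\big(B_{\sigma_i}\geq-R\sqrt{\sigma_i}\text{ for all }i\leq n\big).
\]
The event that $B_{\sigma_i}<-R\sqrt{\sigma_i}$ infinitely often has probability at least $\Phi(-R)$, and hence probability one by Blumenthal's zero-one law. The right-hand side thus tends to $0$ as $n\to\infty$. The argument for $u^-$ is the same.

\emph{Step 2: $\Lambda$ is Lipschitz.} By Step 1 and \eqref{eq:physical}, $\Lambda$ is continuous at $t_0$, and $u\leq1/4$ on $(x_0-2\rho,x_0+2\rho)\times(t_0-\delta,t_0]$ for some $\rho,\delta>0$. Let $T$ and $\theta$ be given by Lemma \ref{lem:sub} with $\beta_\pm=1/4$. We decrease $T$ so that $T<\min(\delta,t_0/2)$ and $\Lambda$ oscillates by at most $\rho/8$ on $[t_0-2T,t_0+2T]$. Since $\Lambda$ has bounded variation, it is differentiable at some $t_1\in(t_0-T,t_0)$. Translate $(\Lambda_{t_1},t_1)$ to the origin, so that $|\Lambda_t|\leq C_0|t|$ on $[-T,2T]$.

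For $t\in[-T/2,0]$, \eqref{eq:FK} gives
\[
u^+(x,t)\leq C\,\P\big(x+B_r>-C_0(|t|+r)\text{ for all }0<r\leq T/2\big)\leq C(|x|+|t|),
\]
and likewise for $u^-$. The interior gradient estimate, in backward cylinders of radius $c\min(|x|,1)$, shows that $f=u(\cdot,0)$ is Lipschitz on $\R$, with $f(0)=0$.

For $h\in(0,T)$, let $f_h=u(\Lambda_h+\cdot,h)$. We claim that
\begin{equation}\label{eq:primitive}
\sup_{x\in\R}\Big|\int_0^x(f_h-f)\Big|\leq Ch.
\end{equation}
Let $f^+=f\chi_{x>0}$. The function $p_h*f^+-u^+(\cdot,h)$ is nonnegative, and its mass is at most $C\,\E(C_0h+B_h^*)^2\leq Ch$. The primitive of $f^+$ is $C^{1,1}$, so convolution with $p_h$ changes it by $O(h)$. So does translation by $\Lambda_h$. This proves \eqref{eq:primitive} for $x>0$, and the case $x<0$ is the same.

The curve $\Lambda^h=\Lambda_{h+\cdot}-\Lambda_h$ is a solution with datum $f_h$. By \eqref{eq:ML}, \eqref{eq:primitive}, and \eqref{eq:contraction} for the datum $f$,
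\[
\|\Lambda^h-\Lambda\|_T\leq Ch+\theta\|\Lambda^h-\Lambda\|_T.
\]
Thus $\Lambda$ is Lipschitz on $[0,T]$, which is a neighborhood of the original time $t_0$.

\emph{Step 3: smoothness.} The function $v(x,t)=u(\Lambda_t+x,t)$ solves $v_t=\frac12v_{xx}+\dot\Lambda v_x$ for $x>0$. It vanishes continuously at $x=0$, by the linear bound of Step 2, which now holds at every time near $t_0$. Since $\dot\Lambda$ is bounded, the boundary $W^{2,1}_p$ estimates \cite[Ch.~VII]{Lieberman} show that $v_x$ is H\"older continuous up to $x=0$. The mass identity in Lemma \ref{lem:basic}(a) then gives $\dot L^+=\frac12v_x(0+,t)$, and similarly $\dot L^-=-\frac\kappa2v_x(0-,t)$. Hence \eqref{eq:stefan} holds and $\dot\Lambda$ is H\"older continuous. Each application of the boundary Schauder estimates \cite[Ch.~IV]{Lieberman} gains half a derivative for $\dot\Lambda$, so $\Lambda\in C^\infty$.
\end{proof}

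The singular times are therefore exactly those which satisfy \eqref{eq:fast}. They form a closed subset of $(0,\infty)$, which has measure zero because $\Lambda$ is differentiable almost everywhere. If a solution is only given on $[0,t_0)$, we say that $t_0$ is singular when \eqref{eq:fast} holds.

Whenever we study a freezing singular time $t_0$, we translate $(\Lambda_{t_0-},t_0)$ to the origin and write
\[
\ell(\sigma)=-\Lambda_{-\sigma},\qquad m(\sigma)=L^+_{0-}-L^+_{-\sigma},\qquad\mu(\sigma)=L^-_{0-}-L^-_{-\sigma}.
\]
Then $\ell=m+\gamma\mu$ and $\ell(\sigma)/\sqrt\sigma\to\infty$. We fix $T\in(0,t_0)$ such that $\ell(\sigma)\geq\sqrt\sigma$ on $(0,T]$. The next lemma shows that the solid is negligible to all orders.

\begin{lem}[Decoupling]\label{lem:flat}
At a freezing singular time, the following hold.
\begin{enumerate}
\item[(a)] For every $N$, $u^-(x,t-)\leq C_N|x|^N$ for $x\in\R$ and $-T<t\leq0$.
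\item[(b)] We have $\mu=O(m^\infty)$ as $\sigma\downarrow0$. In particular, $\ell\sim m$.
\item[(c)] We have $\limsup u(x,t)\geq1$ as $(x,t)\to(0,0)$ with $t<0$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $N$ be even, and choose $R$ so that $x^N/2\leq H_N(x,\kappa t)\leq2x^N$ in the region $\{x\leq-R\sqrt{|t|}\}$. For some $\delta>0$, this region contains the solid at all times in $[-\delta,0)$. Since $u^-$ is bounded, $u^-(x,-\delta)\leq CH_N(x,-\kappa\delta)$ in the solid. Along the backward path in the analogue of \eqref{eq:FK} for $u^-$, the polynomial $H_N(x,\kappa t)$ is a martingale, which is nonnegative until the path leaves the region. Optional stopping gives $u^-(x,t-)\leq CH_N(x,\kappa t)\leq2Cx^N$ in the solid, for $-\delta<t\leq0$. For $t\leq-\delta$ the solid stays away from $x=0$, so the bound is trivial.

(b) On $[-\sigma,0)$ we have $-(m+\mu)(\sigma)\leq\Lambda<0$. Restarting at time $-\sigma$ and using (a), we obtain
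\[
\mu(\sigma)\leq C_N\,\E\big((m+\mu)(\sigma)+\sqrt\kappa B^*_\sigma\big)^N\leq C_N'\,(m+\mu)(\sigma)^N,
\]
because $\sqrt\sigma\leq\ell\leq m+\mu$. The claim follows, since $m+\mu\to0$.

(c) If $u\leq\beta<1$ near the origin for $t<0$, the same restart gives $m(\sigma)\leq\beta\ell(\sigma)+C\,\E B^*_\sigma$. This contradicts $m\sim\ell$ and $\ell/\sqrt\sigma\to\infty$.
\end{proof}

\section{Blow-up rates at an isolated singular time}\label{sec:rates}
In this section, $\Lambda$ is a physical solution on $[0,t_0)$, and $t_0$ is a freezing singular time which is \emph{isolated from the left}: all times in some interval $(t_0-\delta,t_0)$ are regular. We will see in Section \ref{sec:continuation} that this is automatic. We keep the normalization of Lemma \ref{lem:flat}, and set $U(x)=u(x,0-)$ for $x>0$. Our goal is the following.

\begin{prop}\label{prop:rates}
One of the alternatives (i) and (ii) of Theorem \ref{thm:class} holds at $t_0$.
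\end{prop}

\subsection{The integral equation}
We decrease $T$ so that all times in $[-T,0)$ are regular. Since $m>0$, the function $u^+(\cdot,t)$ is not identically zero for $t<0$. By the strong maximum principle and Hopf's lemma, $m'>0$ on $(0,T]$. Let $Y=m(T)$, and define
\[
S=m^{-1}:[0,Y]\to[0,T],\qquad\vep(y)=\frac{S(y)}{y^2},\qquad\eta(y)=\ell(S(y))-y.
\]
The function $S$ is continuous and increasing. By Lemma \ref{lem:flat}, $\vep(y)\to0$ and $\eta(y)=O(y^\infty)$ as $y\downarrow0$. We may thus assume that $\vep\leq1$ and $|\eta(y)|\leq y/4$. Formula \eqref{eq:duhamel} becomes
\begin{equation}\label{eq:duhamel0}
u^+(x,0-)=G(x)-\int_0^Yp_{S(y)}\big(x+y+\eta(y)\big)\,dy,\qquad x\neq0,
\end{equation}
where $G=p_T*u^+(\cdot,-T)$ is entire. The left-hand side vanishes for $x<0$, and this is the only information on $S$ that we will need.

We integrate \eqref{eq:duhamel0} twice, using the kernel
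\[
g_S(x)=\int_0^Sp_r(x)\,dr=\sqrt S\,g_1(x/\sqrt S).
\]
It is even, positive, increasing in $S$, and has integral $S$. Moreover, $g_S'(x)=-2\Phi(-x/\sqrt S)$ for $x>0$, and $g_S''=2p_S-2\delta_0$. By scaling and Gaussian decay,
\begin{equation}\label{eq:kernel}
|g^{(i)}_{S(y)}(\xi)|\leq C_{i,N}\,y^{1-i}\vep(y)^N,\qquad\xi\geq y/2,\quad i,N\geq0.
\end{equation}
The inequality $\Phi(-\xi)\leq\varphi(\xi)/\xi$, applied twice, also gives
\begin{equation}\label{eq:mills}
|g'_{S(y)}(y)|\leq2\vep(y)\,y\,p_{S(y)}(y),\qquad g_{S(y)}(y)\leq2\vep(y)^2y^2p_{S(y)}(y).
\end{equation}
Define
\[
F(x)=\int_0^Yg_{S(y)}(x+y)\,dy,\qquad W(x)=\begin{cases}2\int_0^xQ(y,0)\,dy&x>0,\\0&x\leq0.\end{cases}
\]
Both functions are $C^1$, and $W''=2(1-U)$ on $(0,\infty)$.

We will use the following observation twice. Suppose that a kernel $q$ satisfies
\begin{equation}\label{eq:flatkernel}
|\partial_x^iq(x,y)|\leq C_{i,N}\,y^N\quad\text{for }x\geq-y/2\text{ and all }i,N\geq0.
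\end{equation}
Then $J(x)=\int_0^Yq(x,y)\,dy$ is smooth on $[0,\infty)$, and Taylor's theorem gives
\begin{equation}\label{eq:taylor}
\int_{2z}^Yq(-z,y)\,dy=\sum_{i=0}^N\frac{J^{(i)}(0)}{i!}(-z)^i+O(z^{N+1})\quad\text{as }z\downarrow0,
\end{equation}
because $\int_0^{2z}|\partial_x^iq(0,y)|\,dy=O(z^\infty)$.

\begin{lem}\label{lem:equation}
The function $A=F-W$ is smooth on $[0,\infty)$. If $\sum A_ix^i$ is its Taylor series at $0$, then, for every $N$,
\begin{equation}\label{eq:main}
F(-z)=\sum_{i=0}^NA_i(-z)^i+O(z^{N+1})\quad\text{as }z\downarrow0.
\end{equation}
\end{lem}
\begin{proof}
Let $\Psi_S(x)=g_S(x)+2\max(-x,0)$. Then $\Psi_S''=2p_S$ and $|\Psi_S'|\leq2$. Also $|\Psi_S^{(i+1)}(\xi)|\leq C_i\xi^{-i}$ for $\xi>0$, uniformly in $S$. The kernel
\[
q(x,y)=\Psi_{S(y)}(x+y+\eta(y))-\Psi_{S(y)}(x+y)
\]
therefore satisfies \eqref{eq:flatkernel}, as well as $|q|\leq2|\eta(y)|$ for all $x$. By \eqref{eq:taylor}, the Taylor series of $J=\int_0^Yq\,dy$ at $0+$ is an asymptotic expansion of $J$ on both sides of $0$.

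In the sense of distributions on $(-Y,\infty)$, we have
\[
(F+J)''=2\int_0^Yp_{S(y)}(x+y+\eta(y))\,dy-2\chi_{x<0},\qquad W''=2\chi_{x>0}-2u^+(\cdot,0-).
\]
By \eqref{eq:duhamel0}, $(A+J)''=2G-2$, so $A+J$ is smooth across $0$. The lemma follows, since $A=F$ for $x<0$.
\end{proof}

The part of $F(-z)$ which sees the value of $S$ near $z$ is
\[
I(z)=\int_0^{2z}g_{S(y)}(y-z)\,dy\leq S(2z).
\]
Fix $\vartheta\in(0,1)$. When $S=o(z^2)$, all but $o(S)$ of the mass of $g_S$ lies in $[-\vartheta z,\vartheta z]$. The monotonicity of $S$, and of $g_S$ with respect to $S$, thus gives
\begin{equation}\label{eq:sandwich}
(1-o(1))\,S((1-\vartheta)z)\leq I(z)\leq S((1+\vartheta)z)+o(S(2z))\quad\text{as }z\downarrow0.
\end{equation}
Consequently, if $I$ is regularly varying at $0$, then $S\sim I$. Indeed, the first inequality gives $S(2z)=O(I(z))$, and we then let $\vartheta\downarrow0$ in both. Similarly, $I(z)=O(z^\infty)$ implies $S(z)=O(z^\infty)$.

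\subsection{The dichotomy and the iterated logarithm}
The key estimate bounds $\vep$ by an integral of a much smaller function of $\vep$.

\begin{lem}\label{lem:key}
We have $\int_0^Yp_{S(y)}(y)\,dy=A_2<\infty$. If
\[
K(z)=\int_0^zp_{S(y)}(y)\,dy,
\]
then $\vep(z)\leq C(K(z)+z)$ for small $z$.
\end{lem}
\begin{proof}
Consider the Taylor remainder
\[
\mathcal R(y,z)=g_{S(y)}(y-z)-g_{S(y)}(y)+zg'_{S(y)}(y)-z^2p_{S(y)}(y).
\]
Since $g_S''=2p_S$ is decreasing on $(0,\infty)$, and by \eqref{eq:kernel},
\begin{equation}\label{eq:remainder}
\mathcal R(y,z)\geq0\quad\text{for }y\geq z,\qquad\mathcal R(y,z)\leq Cz^3y^{-2}\vep(y)^2\quad\text{for }y\geq2z.
\end{equation}
As $W(0)=W'(0)=0$, we have $A_0=F(0)$ and $A_1=F'(0)$. Thus \eqref{eq:main} reads
\[
\int_0^Y\big(\mathcal R(y,z)+z^2p_{S(y)}(y)\big)\,dy=A_2z^2+O(z^3).
\]
The integral over $(0,2z)$ is $o(z^2)$, by \eqref{eq:kernel} and $I(z)\leq S(2z)$. The integral of $\mathcal R$ over $(2z,Y)$ is also $o(z^2)$, by \eqref{eq:remainder}. Hence $\int_{2z}^Yp_{S(y)}(y)\,dy\to A_2$. This proves the first claim, and leaves
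\begin{equation}\label{eq:balanceR}
\int_0^Y\mathcal R(y,z)\,dy=O(z^3).
\end{equation}

Let $z$ be small. For $y\leq z$, \eqref{eq:mills} gives $\mathcal R(y,z)\geq-2z^2p_{S(y)}(y)$. For $z\leq y\leq z+\sqrt{S(z)}$, the first term of $\mathcal R$ is at least $g_1(1)\sqrt{S(y)}$. By \eqref{eq:kernel}, the other three are $O(y\vep(y))=o(\sqrt{S(y)})$. Thus $\mathcal R\geq c\sqrt{S(z)}$ on this interval. For all larger $y$, $\mathcal R\geq0$. Inserting these bounds in \eqref{eq:balanceR}, we obtain $cS(z)\leq2z^2K(z)+Cz^3$.
\end{proof}

We can now separate the two regimes.

\begin{lem}\label{lem:loglog}
Either $S(z)=O(z^3)$, or alternative (i) of Theorem \ref{thm:class} holds.
\end{lem}
\begin{proof}
If $K(z)\leq z$ for all small $z$, then $S(z)=O(z^3)$ by Lemma \ref{lem:key}. Assume instead that $K(z_0)>z_0$ for arbitrarily small $z_0$. We have
\begin{equation}\label{eq:ode}
zK'(z)=\frac{e^{-1/(2\vep(z))}}{\sqrt{2\pi\vep(z)}}\leq C\vep(z)^2\leq C(K(z)+z)^2.
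\end{equation}
If $z_0$ is small enough, then $zK'/K\leq4CK\leq1/4$ at every $z\leq z_0$ with $K(z)\geq z$. So $K(z)/z$ is decreasing wherever it is at least $1$, and therefore $K(z)>z$ on all of $(0,z_0]$. It follows that $zK'/K\to0$, so that $K$ is slowly varying. It also follows that $K(y)\leq(y/z)^{1/4}K(z)$ for $z\leq y\leq z_0$. In particular, $z\leq CK(z)^4$, and $\vep(y)\leq C(y/z)^{1/4}K(z)$ for $z\leq z_0$ and $z\leq y\leq Y$. Hence
\begin{equation}\label{eq:tail}
z\int_z^Yy^{-2}\vep(y)^2\,dy\leq CK(z)^2.
\end{equation}

By \eqref{eq:remainder}, \eqref{eq:balanceR}, and \eqref{eq:tail}, $\int_0^{2z}\mathcal R\,dy=O(z^2K(z)^2)$. By \eqref{eq:mills}, this integral equals $I(z)-(1+o(1))z^2K(2z)$. Thus $I(z)\sim z^2K(z)$, and \eqref{eq:sandwich} gives $\vep\sim K$.

In the variable $\tau=\log(1/z)$, the equality in \eqref{eq:ode} now becomes $-dK/d\tau=\exp(-(1+o(1))/(2K))$. Therefore, for $\lambda>0$,
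\[
\frac{d}{d\tau}e^{\lambda/K}=\exp\Big(\frac{\lambda-1/2+o(1)}{K}\Big).
\]
This tends to $\infty$ if $\lambda>1/2$, and to $0$ if $\lambda<1/2$. So, for large $\tau$, $e^{\lambda/K}\geq\tau$ in the first case and $e^{\lambda/K}\leq\tau$ in the second. We conclude that
\[
\frac{S(z)}{z^2}\sim K(z)\sim\frac1{2\log\log(1/z)}.
\]
Inverting, $\ell(\sigma)\sim m(\sigma)\sim\sqrt{2\sigma\log\log(1/\sigma)}$.

Finally, for $x>0$, Lemmas \ref{lem:equation} and \ref{lem:key} give
\[
U(x)-1=\tfrac12\big(A''(x)-F''(x)\big)=\int_0^Y\big(p_{S(y)}(y)-p_{S(y)}(x+y)\big)\,dy+O(x).
\]
For $y\leq x$ we have $p_{S(y)}(x+y)\leq e^{-3/(2\vep(y))}p_{S(y)}(y)$, so this range contributes $(1+o(1))K(x)$. By \eqref{eq:kernel} and \eqref{eq:tail}, the range $y>x$ contributes $O(K(x)^2)$. Hence $U(x)-1\sim K(x)$.
\end{proof}

\subsection{The algebraic rates}
\begin{proof}[Proof of Proposition \ref{prop:rates}]
By Lemma \ref{lem:loglog}, we may assume that $\vep(y)=O(y)$. Then, by \eqref{eq:kernel}, the kernel $g_{S(y)}(x+y)$ satisfies \eqref{eq:flatkernel}. Thus $F$ and $W=F-A$ are smooth on $[0,\infty)$. Let $\sum W_ix^i$ be the Taylor series of $W$ at $0+$. Subtracting \eqref{eq:taylor} from \eqref{eq:main}, we get
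\[
I(z)=-\sum_{i=0}^NW_i(-z)^i+O(z^{N+1})\quad\text{for every }N.
\]
Suppose that some $W_i$ is nonzero, and let $k$ be the first such index. Since $0<I(z)\leq Cz^3$, we have $k\geq3$ and $W_kx^k=-a(-x)^k$ with $a>0$. Then $S(z)\sim I(z)\sim az^k$, and $U-1=-W''/2\sim\binom k2a(-x)^{k-2}$. This is alternative (ii).

It remains to exclude that all the $W_i$ vanish. In that case $U-1$ vanishes at $0+$ together with all its derivatives. Also $I(z)=O(z^\infty)$, and hence $S(y)\leq Cy^5$. Let $\Sigma$ be the closed sector $\{|\arg\zeta|\leq\pi/6\}\subset\mathbb C$. For $\zeta\in\Sigma$ and a small universal $c>0$, we have $\operatorname{Re}w^2\geq cy^2$ on the disc of radius $cy$ centered at $\zeta+y+\eta(y)$. On this disc, $|p_{S(y)}(w)|\leq C\exp(-c'y^{-3})$. Cauchy's estimates give
\[
\big|p^{(i)}_{S(y)}(\zeta+y+\eta(y))\big|\leq C\,i!\,(cy)^{-i}\exp(-c'y^{-3})\leq C^{i+1}\,i!\,i^{i/3},\qquad i\geq1.
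\]
By \eqref{eq:duhamel0}, $U$ extends holomorphically to the interior of $\Sigma$ and smoothly to $\Sigma$, and its derivatives obey bounds of the same form for $|\zeta|\leq1$. Taylor's theorem at $0$ yields $|U(\zeta)-1|\leq C^{i+1}i^{i/3}|\zeta|^i$ for every $i$. Taking $i=\lfloor(eC|\zeta|)^{-3}\rfloor$ for small $\zeta$, we find
\[
|U(\zeta)-1|\leq C\exp(-c|\zeta|^{-3}),\qquad\zeta\in\Sigma,\ |\zeta|\leq1.
\]
The function $w\mapsto U(w^{-1/3})-1$ is then holomorphic and bounded by $Ce^{-c|w|}$ on $\{\operatorname{Re}w\geq1\}$. But any bounded holomorphic $f\not\equiv0$ on this half-plane satisfies $\int_{\operatorname{Re}w=1}|w|^{-2}\log|f(w)|\,|dw|>-\infty$. Hence $U\equiv1$ near $0$, and by analyticity on all of $(0,\infty)$. This contradicts the integrability of $U$.
\end{proof}

In the algebraic case we will also need the shape of the solution on the parabolic scale. By Lemma \ref{lem:basic}(a), for $-T<t\leq0$ and $x>\Lambda_{t-}$,
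\begin{equation}\label{eq:Qcaloric}
\widetilde Q(x,t):=Q(x,t)-\gamma\mu(-t)=\text{const}+x+\int_x^\infty u^+(y,t-)\,dy,
\end{equation}
where $\mu(0):=0$. Thus $\widetilde Q$ is caloric in the liquid. By Lemma \ref{lem:flat}(b) and Proposition \ref{prop:rates}, $Q-\widetilde Q=O(|t|^\infty)$, whatever the order $k$.

\begin{lem}\label{lem:hermite}
If $k\geq3$, then, as $\sigma\downarrow0$, locally uniformly in $\xi\in\R$,
\begin{align}
Q(\xi\sqrt\sigma,-\sigma)&=\tfrac k2\,a\,\sigma^{(k-1)/2}\big(\He_{k-1}(-\xi)+o(1)\big),\label{eq:hermiteQ}\\
u(\xi\sqrt\sigma,-\sigma)-1&=\tbinom k2\,a\,\sigma^{(k-2)/2}\big(\He_{k-2}(-\xi)+o(1)\big).\label{eq:hermiteu}
\end{align}
\end{lem}
\begin{proof}
Fix $R>0$ and let $\mathcal P=\{-R\sqrt{|t|}\leq x\leq1,\ -\delta<t<0\}$. For small $\delta$, this region lies in the liquid. By \eqref{eq:duhamel}, $u$ differs there from a smooth function by
\[
\int_{m(|t|)}^Yp_{S(y)+t}\big(x+y+\eta(y)\big)\,dy.
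\]
Since $m(|t|)/\sqrt{|t|}\to\infty$, we have $x+y+\eta(y)\geq y/2$ in this integral, while $S(y)+t\leq Cy^3$. All the $x$-derivatives of $u$ are therefore bounded in $\mathcal P$. By the heat equation, so are all the derivatives of $\widetilde Q$. We may thus expand $\widetilde Q$ at the origin, first in $t$ along $x=0$, and then in $x$. Its Taylor series is caloric, and reduces at $t=0$ to that of $W'/2$. The leading term is hence $\frac k2aH_{k-1}(-x,t)$, which gives \eqref{eq:hermiteQ}. The same expansion for $\widetilde Q_x=1-u$ gives \eqref{eq:hermiteu}.
\end{proof}

\section{Continuation past a singular time and well-posedness}\label{sec:continuation}
The results of the last two sections put us in the setting of Lemma \ref{lem:crit}.

\begin{prop}[Continuation]\label{prop:continuation}
In the setting of Section \ref{sec:rates}, let $b=\inf\{x>0:Q(x,0)>0\}$. Then $b<\infty$, and $b>0$ if and only if $k$ is even. The physical solution can be continued beyond time $0$, and any two continuations agree for a short time. They satisfy $\Lambda_0=b$ and \eqref{eq:exit}, with $j$ and $a'$ as in Theorem \ref{thm:class}. Moreover, for some $\rho,\delta>0$, all times in $(0,\delta)$ are regular, and
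\begin{equation}\label{eq:after}
u<1\quad\text{on }[-\rho,b+\rho]\times(0,\delta).
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: existence and uniqueness.} We have $b<\infty$ because $U$ is integrable. By Proposition \ref{prop:rates}, $Q(\cdot,0)$ is negative immediately to the right of $0$ when $k$ is even, and positive when $k$ is odd. This proves the claim on $b$.

By Lemma \ref{lem:flat}(a), $Q(x,0)<0$ for small $x<0$. So \eqref{eq:physical} and \eqref{eq:balance} show that any physical continuation has $\Lambda_0=b'\in[0,b]$, with $Q(b',0)=0$. The new datum $f=u(b'+\cdot,0)$ is bounded, and $f(-x)=O(x^\infty)$. For small $x>0$, $f(x)-1$ has constant sign and $|f(x)-1|\geq cx^d$ for some $d\geq1$. This follows from Proposition \ref{prop:rates} if $b'=0$, and from the analyticity of $U$ if $b'>0$.

If $b'<b$, then $Q(\cdot,0)\leq0$ just to the right of $b'$, so the sign of $f-1$ is positive. This is excluded by Lemma \ref{lem:crit}(b). For $b'=b$ the sign is negative, and Lemma \ref{lem:crit}(a) gives existence and uniqueness. From now on, $f=u(b+\cdot,0)$.

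\emph{Step 2: regularity.} Choose $\rho$ so that $u^-(\cdot,0)\leq1/4$ on $[-2\rho,\infty)$, and $u^+(x,0)\leq1-c|x-b|^d$ for $|x-b|\leq2\rho$. We bound each phase by its free heat evolution. For small $t>0$, this gives $u^-\leq1/2$ for $x\geq-\rho$, and $u^+\leq1-c't^{d/2}$ for $x\leq b+\rho$. This proves \eqref{eq:after}. By Lemma \ref{lem:flat}(c) and its analogue for melting, it also shows that small positive times are regular.

\emph{Step 3: the exit rate.} If $b=0$, we put $j=k$. If $b>0$, the analytic function $Q(\cdot,0)$ changes sign at $b$, so it vanishes there to an odd order $j-1$. We now measure $\Lambda$ and $L^\pm$ from their values at time $0$.

Suppose that $j=2$. Then $\beta=U(b)<1$, and $\beta>0$ by the strong maximum principle. Choose $c_\beta>0$ with $c_\beta\Phi(-c_\beta)=\beta\varphi(c_\beta)$, and let $\bar\Lambda_t=c_\beta\sqrt t$. By \eqref{eq:similarity} and scaling, $\Gamma[\bar\Lambda]_t=\bar\Lambda_t+o(\sqrt t)$ for the datum $f$. Then \eqref{eq:contraction} gives $(1-\theta)\|\Lambda-\bar\Lambda\|_t=o(\sqrt t)$, which is \eqref{eq:exit}.

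Suppose that $j\geq3$. Then $1-f(x)\sim\binom j2a'x^{j-2}$ for some $a'>0$, with $a'=a$ if $b=0$. We use a transform identity of the type studied in \cite{BH}. Fix a small $T'>0$ and let $\lambda\to\infty$. Optional stopping of the martingale $e^{-\lambda(x+B_t)-\lambda^2t/2}$ gives
\[
\int_0^\infty e^{-\lambda x}f(x)\,dx=\int_0^{T'}e^{-\lambda\Lambda_t-\lambda^2t/2}\,dL^+_t+O(e^{-c\lambda^2}).
\]
Let $s(y)=\inf\{t:L^+_t\geq y\}$ for $y\leq Y':=L^+_{T'}$. By \eqref{eq:Mbounds}, $L^+_t\geq c\sqrt t$. Hence $s(y)\leq Cy^2$ and $\Lambda_{s(y)}=y+O(y^\infty)$. We change variables to $y=L^+_t$ and replace $\Lambda_{s(y)}$ by $y$, at the cost of an error smaller than any power of $1/\lambda$. Subtracting both sides from $1/\lambda$, we obtain
\[
\int_0^{Y'}e^{-\lambda y}\big(1-e^{-\lambda^2s(y)/2}\big)\,dy\sim\int_0^\infty e^{-\lambda x}(1-f(x))\,dx\sim\tfrac12\,j!\,a'\lambda^{1-j}.
\]
Restricting the first integral to $[1/\lambda,2/\lambda]$ shows that $s(y)=O(y^j)$. We may then replace $1-e^{-\lambda^2s/2}$ by $\lambda^2s/2$, with an error $O(\lambda^{3-2j})=o(\lambda^{1-j})$. Thus $\int_0^{Y'}e^{-\lambda y}s(y)\,dy\sim j!\,a'\lambda^{-j-1}$. Since $s$ is monotone, Karamata's Tauberian theorem \cite[Sec.~XIII.5]{Feller} gives $s(y)\sim a'y^j$, and \eqref{eq:exit} follows.
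\end{proof}

To count the singular times, we use Sturm's theorem \cite{Angenent,Matano} in the following form. If $v$ is continuous on a closed space-time rectangle, solves a heat equation inside, and does not vanish on the lateral sides, then the number of sign changes of $v(\cdot,t)$ is nonincreasing in $t$.

\begin{lem}[Loss of sign changes]\label{lem:drop}
The function $Z$ is finite and nonincreasing on every interval of regular times. Across a singular time of order $k$ which is isolated from the left, it decreases by at least $2\lfloor k/2\rfloor$.
\end{lem}
\begin{proof}
At regular times, $u<1$ near the front and near infinity, locally uniformly in time. So $Z$ is finite by analyticity, and nonincreasing by Sturm's theorem, applied to $u-1$ in each phase.

For the second claim, we may assume that the singular time is freezing and is normalized as above. Take $\rho$ small in \eqref{eq:after}, so that $u(\cdot,0-)<1$ at $-\rho$ and at $b+\rho$. On each of the half-lines $x\leq-\rho$ and $x\geq b+\rho$, the function $u$ solves a heat equation across $t=0$. The number of sign changes on them does not increase.

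On $[-\rho,b+\rho]$ there are no sign changes for small $t>0$. For small $t<0$, their number is even, since $u<1$ at both endpoints. If $k=2$, it is at least $2$, because $U>1$ somewhere in $(0,b)$. If $k\geq3$, then \eqref{eq:hermiteu} provides $k-1$ consecutive points at which $u-1$ has alternating signs, starting with a positive one. The number is then at least $k-1$. Being even, it is at least $2\lfloor k/2\rfloor$.
\end{proof}

We are ready to prove the main results.

\begin{proof}[Proof of Theorems \ref{thm:class} and \ref{thm:count}]
Let $\Lambda$ be a physical solution on $[0,t_*)$, where $t_*\leq\infty$, and let $t_1\in(0,t_*)$ be regular. Since the singular set is closed, the first singular time after $t_1$, if there is one, is isolated from the left. By Proposition \ref{prop:continuation}, it is followed by an interval of regular times, and by Lemma \ref{lem:drop}, $Z$ drops across it by at least $2\lfloor k/2\rfloor\geq2$. We repeat the argument from a time in that interval. After at most $Z(t_1)/2$ steps there are no singular times left, and \eqref{eq:count} holds.

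Almost every time is regular, so $t_1$ can be taken arbitrarily small. Every singular time is thus isolated, and Theorem \ref{thm:class} follows from Propositions \ref{prop:regular}, \ref{prop:rates}, and \ref{prop:continuation}.

Suppose finally that $u_0$ is continuous and compactly supported, with $u_0(0)=0$. Then $\Lambda_0=0$, and $u\leq1/2$ on some set $[-\rho,\rho]\times[0,\delta]$ which contains the front in its interior. By Lemma \ref{lem:flat}(c), all times in $(0,\delta)$ are regular. Sturm's theorem on $\{|x|\geq\rho\}$ gives $Z(t)\leq Z(0)$ for these times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
(a) It suffices to show that a physical solution on a bounded interval $[0,t_0)$ can be continued beyond $t_0$, and that any two continuations agree for a short time. If $t_0$ is not singular, then $u(\cdot,t_0-)$ tends to $0$ at the front, by Proposition \ref{prop:regular}. So \eqref{eq:physical} allows no jump, and Lemma \ref{lem:sub} applies. If $t_0$ is singular, the preceding proof, with $t_*=t_0$, shows that it is isolated from the left. Then Proposition \ref{prop:continuation} applies.

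(b) Existence and uniqueness follow from Lemma \ref{lem:sub} and part (a). By \eqref{eq:H} and Lemma \ref{lem:basic}(a), $u$ is bounded by a constant smaller than $1$ near the origin. By Lemma \ref{lem:flat}(c), there are no singular times in some interval $(0,\delta)$. By Theorem \ref{thm:class}, there are finitely many in $[\delta,\infty)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nonunique}]
By symmetry, $\Lambda\equiv0$ is a physical solution. By \eqref{eq:similarity},
\[
\Gamma[c\sqrt{\cdot}\,]_t=\beta\psi(c)\sqrt t+o(\sqrt t),\qquad\psi(c)=\frac{\varphi(c)}{\Phi(-c)}-\frac{\varphi(c)}{\Phi(c)}.
\]
Here $\psi(0)=0$, $\psi'(0)=4/\pi$, and $\psi(c)\sim c$ as $c\to\infty$. We can thus choose $0<c_1<c_2$ with $\beta\psi(c_1)>c_1$ and $\beta\psi(c_2)<c_2$. The formulas \eqref{eq:ML} define $\Gamma$ on all bounded functions, and $\Gamma$ preserves order because $\gamma=-1$. For small $T$, it maps the complete lattice of functions with $c_1\sqrt t\leq\Lambda_t\leq c_2\sqrt t$ on $[0,T]$ into itself. By Tarski's theorem, it has a fixed point $\Lambda=L^+-L^-$ there.

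This function has one-sided limits. If it has a left or right jump of size $\Delta$, then the corresponding jumps of $M^\pm$ lie in $[0,(\pm\Delta)_+]$. Hence $|\Delta|\leq\beta|\Delta|$, and $\Lambda$ is continuous. By Theorem \ref{thm:wp}(a), it extends to a global physical solution. Since $u\leq\beta<1$, Lemma \ref{lem:flat}(c) shows that there are no singular times. The third solution is $-\Lambda$.
\end{proof}

\section{Generic singularities}\label{sec:generic}
In this section we work under the assumptions of Theorem \ref{thm:generic}. We fix $\alpha_1<\alpha_2$, and use the superscripts $1$ and $2$ for the corresponding solutions. We first show that they are ordered, despite the jumps in both directions.

\begin{lem}\label{lem:comparison}
We have $\Lambda^1\leq\Lambda^2$. Moreover, for every $\delta>0$ there exists $c>0$ such that $Q^2\leq Q^1-c$ on $\R\times[\delta,\infty)$.
\end{lem}
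\begin{proof}
Since $\gamma=-1$, \eqref{eq:ML}--\eqref{eq:Q} give, for all $x\in\R$ and $t>0$,
\[
Q(x,t)=x-\alpha\,\E\int_0^{M^+_{t-}\vee(x-B_t)}u_0(y)\,dy+\E\int_0^{M^-_{t-}\vee(\sqrt\kappa B_t-x)}u_0(-y)\,dy.
\]
The right-hand side is nonincreasing with respect to $\Lambda$. Hence, if $\Lambda^1\leq\Lambda^2$ on $[0,t)$, then
\begin{equation}\label{eq:Qorder}
Q^2(\cdot,t)\leq Q^1(\cdot,t)-(\alpha_2/\alpha_1-1)L^{+,1}_{t-}.
\end{equation}
As $L^{+,1}_{t-}$ is positive and nondecreasing, it remains only to prove that $\Lambda^1\leq\Lambda^2$.

For small $t$, monotonicity and \eqref{eq:contraction} give $\Lambda^1\leq\Gamma^2[\Lambda^1\vee\Lambda^2]\leq\Lambda^2+\theta\|(\Lambda^1-\Lambda^2)_+\|_t$ on $[0,t]$. So the order holds initially. Suppose that it holds on $[0,t)$. By right-continuity, it is enough to show that $\Lambda^1_t<\Lambda^2_t$. Assume instead that $\Lambda^2_t\leq\Lambda^1_t$. If $\Lambda^2_t\geq\Lambda^1_{t-}$, then \eqref{eq:physical} and \eqref{eq:balance} give $Q^1(x,t)\leq0=Q^2(x,t)$ at $x=\Lambda^2_t$. Otherwise $\Lambda^2_t<\Lambda^1_{t-}\leq\Lambda^2_{t-}$, and $Q^1(x,t)=0\leq Q^2(x,t)$ at $x=\Lambda^1_{t-}$. Both cases contradict \eqref{eq:Qorder}.
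\end{proof}

At a singular time with $(k,j)\neq(2,2)$, a region where $Q<0$, enclosed by two curves where $Q>0$, shrinks to a point exactly when the front reaches it. The strict inequality of Lemma \ref{lem:comparison} prevents two parameters from sharing such a region.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Suppose that $\Lambda=\Lambda^\alpha$ has a freezing singular time $t_0$ with $(k,j)\neq(2,2)$. If $k\geq3$, let $x_*=\Lambda_{t_0-}$, so that \eqref{eq:hermiteQ} describes $Q$ near $(x_*,t_0)$. Otherwise $k=2$ and $j\geq4$, and we let $x_*=\Lambda_{t_0}$. The caloric function \eqref{eq:Qcaloric} is then smooth near $(x_*,t_0)$ for $t\leq t_0$, and its Taylor expansion gives
\[
Q(x_*+\xi\sqrt\sigma,t_0-\sigma)=\tfrac j2\,a'\sigma^{(j-1)/2}\big(\He_{j-1}(\xi)+o(1)\big).
\]
In both cases $x_*\leq\Lambda_{t_0}$, and the limiting polynomial takes the signs $+,-,+$ on three consecutive intervals. Write $P_\xi(t)=x_*+\xi\sqrt{t_0-t}$. There exist $\xi_1<\xi_2<\xi_3<\xi_4$ and $\delta\in(0,t_0)$ such that, for $t\in(t_0-\delta,t_0)$:
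\begin{enumerate}
\item[(1)] $\Lambda_t<P_{\xi_1}(t)$;
\item[(2)] $Q>0$ along $P_{\xi_1}$ and $P_{\xi_4}$, while $Q<0$ along $P_\xi$ for every $\xi\in[\xi_2,\xi_3]$;
\item[(3)] $Q\to0$ uniformly between $P_{\xi_1}$ and $P_{\xi_4}$ as $t\uparrow t_0$.
\end{enumerate}
We assign to $\alpha$ a point $(\bar x,\bar t)\in\mathbb Q^2$ with $t_0-\delta<\bar t<t_0$ and $P_{\xi_2}(\bar t)<\bar x<P_{\xi_3}(\bar t)$.

We claim that this assignment is injective. Suppose that $\alpha_1<\alpha_2$ receive the same point, and let $t_0^1$ and $t_0^2$ be their singular times. Let $P$ be the parabola of the first family that passes through $(\bar x,\bar t)$. By (2) and Lemma \ref{lem:comparison},
\[
Q^2(P(t),t)\leq-c<0,\qquad\bar t\leq t<t_0^1.
\]
By (2) for the second family, $P$ stays between $P^2_{\xi_1}$ and $P^2_{\xi_4}$ for $\bar t\leq t<\min(t_0^1,t_0^2)$. By (3), this is only possible if $t_0^1<t_0^2$. But then (1) and Lemma \ref{lem:comparison} give
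\[
x^1_*=P(t^1_0)\geq P^2_{\xi_1}(t_0^1)>\Lambda^2_{t^1_0}\geq\Lambda^1_{t^1_0}\geq x_*^1,
\]
a contradiction. Hence only countably many $\alpha$ have a freezing singular time with $(k,j)\neq(2,2)$.

The reflection that exchanges the phases replaces $\Lambda$ by $-\Lambda$ and $Q(x,\cdot)$ by $-Q(-x,\cdot)$, up to a rescaling of time. It preserves both conclusions of Lemma \ref{lem:comparison}, with the indices exchanged. The same argument thus applies to melting singular times.
\end{proof}

\begin{rem}
The assumption that $u_0(x)\to0$ was only used to define the solutions $\Lambda^\alpha$ and to order them near $t=0$. The proof applies to any family of physical solutions that is nondecreasing in $\alpha$. An example is the family of minimal solutions of the one-phase problem, for any $u_0$ with a finite first moment, which are physical by \cite[Thm.~6.5]{CRS}.
\end{rem}

\end{document}
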